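# HYPERBOLIC OPERATORS WITH HÖLDER COEFFICIENTS AND NO LOSS OF DERIVATIVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study second order strictly hyperbolic operators whose coefficients are smooth in space and only Hölder continuous in time. We show that a non-degenerate dependence on the space variables suppresses the resonances responsible for the log-Lipschitz threshold. For $\partial_t^2-r(t)\operatorname{div}(A(t,x)\nabla)$, with $A$ smooth, there is an $\alpha<1$ such that the Cauchy problem is locally well posed for all positive $r\in C^\alpha$ if and only if $A$ satisfies a Poisson bracket condition. In that case no derivative is lost. In one space dimension, under a curvature condition, the critical exponent is $3/4$. We also give a sufficient condition for general Hölder coefficients. It implies that one generic smooth perturbation removes the loss from all operators whose coefficients depend only on time and have Hölder exponent close to $1$.

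**Mathematics Subject Classification.** Primary: 35L15; Secondary: 35B45, 35B65, 35S30.

**Keywords.** Hyperbolic operators, non-Lipschitz coefficients, energy estimates, parametric resonance, Poisson brackets.

## 1. Introduction

On the strip $[0,T]\times\mathbb R^N$, consider the operator
$$Lu=\partial_t^2u-\sum_{i,j=1}^N\partial_i\big(a_{ij}(t,x)\,\partial_ju\big),\qquad c_0|\xi|^2\le a(t,x)\xi\cdot\xi\le C_0|\xi|^2,\tag{1.1}$$
where $a$ is real symmetric and $c_0>0$. When $a$ is Lipschitz in $t$ and smooth in $x$, one has, for every $\sigma\in\mathbb R$ and $t\in[0,T]$,
$$\|u(t)\|_{H^{\sigma+1}}+\|\partial_tu(t)\|_{H^\sigma}\le C_\sigma\Big(\|u(0)\|_{H^{\sigma+1}}+\|\partial_tu(0)\|_{H^\sigma}+\int_0^t\|Lu(s)\|_{H^\sigma}\,ds\Big).\tag{1.2}$$
The question is how much regularity in time is really needed.

For coefficients depending only on $t$, Colombini, De Giorgi and Spagnolo [6] showed that log-Lipschitz continuity gives (1.2) with a finite loss of derivatives. They also found a coefficient, Hölder continuous of every exponent below $1$, for which the Cauchy problem is not well posed in $C^\infty$. The log-Lipschitz modulus is optimal [10], and some loss occurs in every class defined by a modulus weaker than Lipschitz [5]. Tarama [18] replaced first differences by second differences, and so reached the Zygmund and log-Zygmund classes.

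Dependence on $x$ was treated by Colombini and Lerner [10] and by Colombini and Métivier [11], for log-Lipschitz coefficients. Colombini, Del Santo, Fanelli and Métivier [8] allowed, in any dimension, coefficients which are log-Zygmund in time and log-Lipschitz in space, with a loss growing linearly in time. Estimates without loss under Zygmund conditions are proved in [9] and [7].

All these conditions are within a logarithm of one derivative in time. Recently Ghisi and Gobbino [12] constructed particular speeds $c(t)$ which are much rougher and cause no loss. In view of [6], however, no such result holds for a whole Hölder class of coefficients depending only on time.

In the works above, dependence on $x$ is an additional difficulty. The aim of this paper is to show that it is, in general, a source of well-posedness. Take, near the origin,
$$L=\partial_t^2-r(t)\,\partial_x\big(e^{\varepsilon tx}\,\partial_x\big).$$
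For $\varepsilon=0$ no Hölder exponent below $1$ is sufficient. For $\varepsilon\ne0$ we prove that (1.2) holds for **every** positive $r\in C^\alpha$ with $\alpha>3/4$, and that $3/4$ cannot be lowered. In any dimension, we characterize the smooth backgrounds for which some Hölder exponent below $1$ suffices.

The mechanism is the following. At frequency $\lambda$, a $C^\alpha$ coefficient converts forward waves into backward waves, and conversely, at a rate up to $\lambda^{1-\alpha}$. Growth requires many conversions in phase with one another. If the coefficient depends only on time, all the converted waves have the same frequency and a single oscillation feeds them all. In general their frequency depends on the broken ray they have followed, and by Plancherel's theorem the coefficient can resonate with only a few of them. The coupling then becomes a smoothing operator after integration in time.

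Several ideas come from elsewhere. Detuning of parametric instabilities by inhomogeneity is classical in plasma physics, for a pump with a prescribed phase [17]; here the pump is arbitrary. For $N=1$ our curvature is that of a planar three-web, and our smoothing estimate is related to Christ's trilinear inequalities [3]. The bracket condition is modelled on subellipticity [13, Ch. XXVII], and the use of iterated maps on the theory of Radon transforms [4]. We also use wave packets as in [14, 15], a sublevel argument from [2], and a formal version of Nagano's orbit theorem [16].

Section 2 contains the statements and Section 3 the tools. The energy estimates are proved in Section 4, and the counterexamples are built in Section 5.

## 2. Basic definitions and main results

Throughout, $L$ is as in (1.1), with $a\in C^\alpha([0,T];C_b^\infty(\mathbb R^N))$ and $1/2\le\alpha<1$. We set
$$g_t(x,\xi)=a(t,x)\xi\cdot\xi,\qquad h_t=\sqrt{g_t},\qquad H_f=\{f,\cdot\}=\partial_\xi f\cdot\partial_x-\partial_xf\cdot\partial_\xi .$$
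We fix an open set $\Omega\subset\mathbb R^N$ and a closed set $K\subset\Omega$ at positive distance from $\mathbb R^N\setminus\Omega$. The choice $K=\Omega=\mathbb R^N$ is allowed.

**Definition 2.1.** $L$ has *no loss on $K$* if (1.2) holds for all $\sigma$, all $t$ and all $u\in W^{2,1}(]0,T[;H^\infty)$ supported in $[0,T]\times K$.

The first two theorems concern coefficients of the form
$$a(t,x)=r(t)A(t,x),\qquad A\in C_b^\infty([0,T]\times\mathbb R^N),\quad r\in C^\alpha([0,T]),\quad r\ge r_0>0,\tag{2.1}$$
with $A$ uniformly positive definite. There we assume that $\Omega$ is bounded or that $A$ is periodic in $x$. We write $k_t=\sqrt{A\xi\cdot\xi}$ and $\kappa=\sqrt r$, so that $h_t=\kappa(t)k_t$.

**Definition 2.2.** $A$ is of *type at most $m$* at $(t,x,\xi)$, $\xi\neq0$, if one of the brackets
$$\{\partial_t^{j_1}k,\{\partial_t^{j_2}k,\dots,\partial_t^{j_l}k\}\dots\},\qquad l\ge2,\quad (j_1+1)+\dots+(j_l+1)\le m,$$
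is nonzero at that point. It is of *finite type* there if this holds for some $m$.

We say that $L$ *breaks down at* $(t_*,x_*)$, where $0<t_*\le T$, if the following holds. The function $r$ is smooth on $[0,t_*[$, and there are smooth data, supported in $|x-x_*|\le Ct_*$, for which the solution of $Lu=0$ has $(u,\partial_tu)(t)$ unbounded in $\mathcal D'$ as $t\uparrow t_*$. Here $C$ depends only on the bounds of $A$. Breakdown excludes every estimate with a finite loss.

**Theorem 2.3.** *Let $a$ be as in (2.1).*

*(i) If $A$ is of type at most $m$ on $[0,T]\times\overline\Omega\times S^{N-1}$ and $\alpha>1-\frac1{32m^3}$, then $L$ has no loss on $K$.*

*(ii) If $A$ is not of finite type at some $(t_*,x_*,\xi_*)$ with $t_*>0$, there is a positive $r\in\bigcap_{\alpha<1}C^\alpha$ for which $L$ breaks down at $(t_*,x_*)$.*

Type at most $m$ is an open condition, and the initial time may be moved close to $t_*$. So finite type at $(t_*,x_*,\xi)$ for all $\xi\ne0$ is necessary and sufficient for some Hölder class of factors $r$ to give well-posedness near $(t_*,x_*)$.

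In the least degenerate cases the exponent is far from $1$. Dots denote time derivatives, and $H=H_{k_t}$.

**Theorem 2.4.** *Let $a$ be as in (2.1).*

*(i) If $N=1$, $\partial_t\partial_x\log A\neq0$ on $[0,T]\times\overline\Omega$ and $\alpha>3/4$, then $L$ has no loss on $K$.*

*(ii) If $N=1$, then for every $A$ and every $(t_*,x_*)$ with $t_*>0$ there is a positive $r\in\bigcap_{\alpha<3/4}C^\alpha$ for which $L$ breaks down at $(t_*,x_*)$.*

*(iii) Let $N\geq 1$. Assume that at each point of $[0,T]\times\overline\Omega\times S^{N-1}$ either $H\dot k\ne0$ or $3\sqrt{r_0}\,|H^2\dot k|>|H\ddot k|$. If $\alpha>7/8$, then $L$ has no loss on $K$.*

For $N=1$ one has $H\dot k=\frac12A\,\xi\,\partial_t\partial_x\log A$. Thus (i) assumes the first alternative of (iii) everywhere. The matrix $A=e^{t|x|^2}I$ satisfies (iii) near $x=0$ in every dimension.

The product form (2.1) is not essential.

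**Theorem 2.5.** *Let $a\in C^\alpha([0,T];C_b^\infty)$. Assume that, for some $m\ge1$ and $c>0$,*
$$\sum_{j=1}^m\big|H_{g_t}^j\,g_{t'}(x,\xi)\big|\ge c\,|t-t'|\qquad\text{for }x\in\Omega,\ |\xi|=1,\ |t-t'|\le c.\tag{2.2}$$
*If $\alpha>1-\delta_m$, where $\delta_m=\frac{2^{-m-4}}{(m+1)(m+3)}$, then $L$ has no loss on $K$.*

Condition (2.2) says that the geodesic flow of the metric frozen at time $t$ does not conserve the Hamiltonian frozen at time $t'$. It is generic in the following strong sense. Let $\mathrm{Sym}$ be the space of real symmetric $N\times N$ matrices.

**Theorem 2.6.** *Let $m=N^2+3N+1$ and $\alpha>1-\delta_m$. There is an open dense set of $A\in C^\infty([0,T]\times\mathbb T^N;\mathrm{Sym})$ with the following property. For every $R\in C^\alpha([0,T];\mathrm{Sym})$ such that $a=R(t)+A(t,x)$ is positive definite, $L$ has no loss on $\mathbb R^N$.*

In particular, a single arbitrarily small smooth perturbation removes all the counterexamples of [5, 6, 10] whose coefficients depend only on time and lie in $C^\alpha$.

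**Remark 2.7.** For $K=\mathbb R^N$, the usual duality argument [13, Ch. XXIII] applies, since $L$ is formally self-adjoint and the hypotheses are invariant under time reversal. It gives a unique solution in $C([0,T];H^{\sigma+1})\cap C^1([0,T];H^\sigma)$ for data in $H^{\sigma+1}\times H^\sigma$ and source in $L^1(H^\sigma)$.

For compact $K$ in (2.1), the constants depend on $r$ only through $r_0$ and $\|r\|_{C^\alpha}$. Mollifying $r$ and using finite propagation speed gives the same conclusion among solutions supported in $K$, provided the $\sqrt{C_0}\,T$-neighbourhood of the spatial supports of the data and source lies in the interior of $K$.

**Remark 2.8.** Unlike [8], we assume smoothness in $x$. Among the numerical exponents only $3/4$ is claimed to be optimal, and the endpoint $\alpha=3/4$ is left open.

## 3. Tools

We write $\operatorname{Op}$ for the Weyl quantization and use the standard calculus in the classes $S^\nu$ [13, Ch. XVIII]. For large $\lambda$ we put
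$$\ell=\lambda^{-1/2},\qquad \operatorname{Op}_\lambda(f)=\operatorname{Op}\big(f(x,\xi/\lambda)\big).$$
In this section $h_t$ is any real function, continuous in $t$ with values in $C_b^\infty(\mathbb R^{2N})$. We denote by $\Phi_\pm^{t,s}$ the flow of $\pm H_{h_t}$ from time $s$ to time $t$, and by $U_\pm(t,s)$ the unitary propagator of $\partial_t\pm i\lambda\operatorname{Op}_\lambda(h_t)$.

### 3.1. Wave packets

A *packet at* $\rho=(x,\xi)$ is a function
$$x'\mapsto\lambda^{N/4}e^{i\lambda\xi\cdot(x'-x)}\,v\big((x'-x)/\ell\big),$$
where the profile $v$ is bounded in the Schwartz space, uniformly in all parameters. The normalized Gaussian profile $\pi^{-N/4}e^{-|\cdot|^2/2}$ gives the coherent state $\varphi_\rho$.

The map $\mathcal T\psi(\rho)=(\lambda/2\pi)^{N/2}\langle\psi,\varphi_\rho\rangle$ is an isometry of $L^2(\mathbb R^N)$ into $L^2(\mathbb R^{2N})$. Set
$$\psi^*(\rho)=\ell^{-2N}\int\big(1+|\rho-\rho'|/\ell\big)^{-2N-1}|\mathcal T\psi(\rho')|\,d\rho'.$$
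Then $\|\psi^*\|_{L^2}\le C\|\psi\|_{L^2}$, and the values of $\psi^*$ at points $O(\ell)$ apart are comparable.

**Lemma 3.1.** *Let $w$ be a packet at $\rho$.*

*(a) For $f\in C_b^\infty$, $\operatorname{Op}_\lambda(f)w=f(\rho)w+\ell\tilde w$, where $\tilde w$ is a packet at $\rho$.*

*(b) $U_\pm(t,s)w$ is a packet at $\Phi_\pm^{t,s}\rho$.*

*(c) $|\langle\psi,w\rangle|\le C\lambda^{-N/2}\psi^*(\rho)$.*

*Proof.* These facts are standard; see [14, 15]. On profiles, $\operatorname{Op}_\lambda(f)$ acts with symbol $z\mapsto f(\rho+\ell z)$, so (a) is Taylor's formula.

For (b), let $\rho(t)$ be the trajectory. Up to a scalar phase, the profile solves $i\partial_tv=\pm\operatorname{Op}(b_t)v$, where
$$b_t(z)=\ell^{-2}\big(h_t(\rho(t)+\ell z)-h_t(\rho(t))-\ell\,\nabla h_t(\rho(t))\cdot z\big).$$
This symbol is real, vanishes to second order at $0$, and has bounded derivatives of every order $\ge2$. Commuting with monomials in $(x,D)$ and applying Gronwall's lemma bounds all the Schwartz seminorms of $v$.

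Finally, $\langle w,\varphi_{\rho'}\rangle$ decays rapidly in $|\rho-\rho'|/\ell$, which gives (c). ∎

### 3.2. Resonance coefficients

Let $q(t,\rho)$ be measurable in $t$ and bounded in $C_b^\infty(\mathbb R^{2N})$. Divide $[0,T]$ into equal intervals $J=[t_J,t_J+|J|[$ with $\ell/2\le|J|\le\ell$. For $t\in J$ define
$$F(t,\rho)=\sup_{|v|+\ell|v'|\le1}\ \frac1\ell\,\Big|\int_Jq(s,\rho)\,e^{i\Theta(s,\rho)}v(s)\,ds\Big|,\qquad\Theta(s,\rho)=2\lambda\int_{t_J}^sh_{s'}(\rho)\,ds'.\tag{3.1}$$
Clearly $F\le C$. The next lemma says that $F(t,\cdot)$ can be large only near a few level sets of $h_t$.

**Lemma 3.2.** *Let $t\in J$, and let $\mathsf m$ be a finite positive measure carried by a set $S$ of bounded diameter. Assume that*
$$h_s(\rho)=\theta(s)h_t(\rho)+\beta(s)+O(\ell)\qquad(s\in J,\ \rho\in S),\tag{3.2}$$
*where $\theta,\beta$ are real and $C^{-1}\le\theta\le C$. Then*
$$\int F(t,\rho)^2\,d\mathsf m(\rho)\le C\sup_{\omega\in\mathbb R}\mathsf m\{\rho:|h_t(\rho)-\omega|\le\ell\}.$$

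*Proof.* Let $D\supset S$ be a ball of fixed radius. Define $G(\omega)$ by (3.1), with $h_{s'}(\rho)$ replaced by $\theta(s')\omega+\beta(s')$ and with an additional supremum over $\rho\in D$.

Since $\lambda\ell=1/\ell$, a change of size $O(\ell)$ in $h$ can be absorbed into $v$. Thus $F(t,\rho)\le CG(\omega)$ whenever $\rho\in S$ and $|h_t(\rho)-\omega|\le\ell$. Averaging over these $\omega$, we see that it suffices to prove $\int G^2d\omega\le C\ell$.

Put
$$I(s,\rho,\omega)=\int_{t_J}^sq(s',\rho)\exp\Big(2i\lambda\int_{t_J}^{s'}(\theta\omega+\beta)\Big)ds'.$$
Plancherel's theorem, in the variable $\int\theta$, gives $\int|\partial_\rho^\gamma I|^2d\omega\le C_\gamma\ell/\lambda=C_\gamma\ell^3$. By Sobolev's embedding on $D$, we get $\int\sup_{\rho\in D}|I|^2d\omega\le C\ell^3$ for each $s$. An integration by parts bounds $G$ by
$$\ell^{-1}\sup_D|I(t_J+|J|,\cdot,\omega)|+\ell^{-2}\int_J\sup_D|I(s,\cdot,\omega)|\,ds,$$
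and the claim follows. ∎

### 3.3. Sublevel sets

**Lemma 3.3.** *(a) Let $\phi$ be real on a box $\Pi\subset\mathbb R^j$, with a continuous iterated derivative satisfying $|\partial_1\cdots\partial_j\phi|\ge b>0$. Then, for every $\omega$,*
$$|\{|\phi-\omega|\le\varepsilon\}|\le C_j|\Pi|\,\big(\varepsilon/(b|\Pi|)\big)^{2^{-j-1}}.$$

*(b) Let $Q(s',s_n)$ be a real polynomial of degree at most $m$, with $\sup_{[0,1]^n}|\nabla_{s'}Q|\ge c>0$. Then*
$$\int_0^1\sup_\omega\big|\{s'\in[0,1]^{n-1}:|Q(s',s_n)-\omega|\le\varepsilon\}\big|\,ds_n\le C\varepsilon^{1/(2m)}.$$

*Proof.* (a) We follow [2]. Rescale so that $\Pi=[0,1]^j$ and $b=1$, and call the set $E$. By $j$ applications of the Cauchy–Schwarz inequality, $|E|^{2^j}$ is at most the measure of the pairs $(y,y')$ spanning a box with all its vertices in $E$. Integrating the derivative over such a box gives $\prod|y_i-y_i'|\le2^j\varepsilon$. These pairs have measure $O(\varepsilon^{1/2})$.

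(b) Choose $i<n$ with $\sup|\partial_iQ|\ge c/n$. The Remez inequality [1] states that $|\{|P|\le\varepsilon\sup|P|\}|\le C\varepsilon^{1/m}$ on the cube, for nonzero polynomials $P$ of degree at most $m$. So $\{|\partial_iQ|\le\varepsilon^{1/2}\}$ has measure $O(\varepsilon^{1/(2m)})$. On each line in the $i$-th direction, the complement of this set consists of boundedly many intervals, on which $Q$ is monotone with slope at least $\varepsilon^{1/2}$. ∎

## 4. Proof of the energy estimate for $L$

We prove Theorems 2.3(i), 2.4(i), 2.4(iii) and 2.5 together. Let $\delta_0$ be $1/(32m^3)$, $1/4$, $1/8$ or $\delta_m$, respectively. In every case $1-\alpha<\delta_0$.

### 4.1. Reduction to a first order system

Extend $a$ by constants outside $[0,T]$ and put $\tilde h=(1+g)^{1/2}$. As in [6, 8], we regularize in time at the scale given by the frequency. With a non-negative mollifier $\varrho$, set
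$$b(t,x,\xi)=\int\varrho(s)\,\tilde h\big(t-s/\langle\xi\rangle,x,\xi\big)\,ds .$$
Uniformly in $t$, the symbol $b$ is elliptic in $S^1$, while
$$d=\tilde h-b\quad\text{and}\quad e=\partial_tb/(2b)\quad\text{belong to }S^{1-\alpha}.$$

Let $P=\operatorname{Op}(b^{-1/2})\partial_tu$ and $X=\operatorname{Op}(b^{1/2})u$. We have $\tilde h^2/b=\tilde h+d+d^2/b$, and $d^2/b\in S^0$. Hence, up to terms of order zero and the source term,
$$\partial_tX=\operatorname{Op}(\tilde h-d)P+\operatorname{Op}(e)X,\qquad\partial_tP=-\operatorname{Op}(\tilde h+d)X-\operatorname{Op}(e)P.$$
Cut $h$ off near $\xi=0$, keeping its name. Then $z_\pm=P\mp iX$ satisfy
$$\partial_tz_\pm\pm i\operatorname{Op}(h_t)z_\pm=\operatorname{Op}(q_\pm)z_\mp+f_\pm,\qquad q_\pm=-e\pm id\in S^{1-\alpha}.\tag{4.1}$$
If $E_\sigma(t)$ denotes the left side of (1.2), then
$$\|f\|_{H^{\sigma+1/2}}\le C\big(E_\sigma+\|Lu\|_{H^\sigma}\big),\qquad C^{-1}\|z\|_{H^{\sigma+1/2}}\le E_\sigma\le C\big(\|z\|_{H^{\sigma+1/2}}+E_{\sigma-1}\big).\tag{4.2}$$

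Let $U_\pm(t)$ be the propagators, from time $0$, of the left side of (4.1). They are unitary on $L^2$ and bounded, with their inverses, on every $H^\sigma$. Fix a closed uniform neighbourhood $K'$ of $K$, still at positive distance from $\mathbb R^N\setminus\Omega$. The main step is the following smoothing property.

**Proposition 4.1.** *Let $q_t$ be measurable in $t$, bounded in $S^\nu$, and zero for $x\notin K'$. For all $\delta<\delta_0$ and all $\sigma$, the operators*
$$\int_0^TU_\pm(t)^{-1}\operatorname{Op}(q_t)\,U_\mp(t)\,dt$$
*map $H^\sigma$ into $H^{\sigma-\nu+\delta}$, with norms controlled by finitely many seminorms of $q$.*

The proof occupies Subsections 4.2–4.6.

### 4.2. The coupling term

By taking adjoints we may consider the upper signs only. Decompose $q$ dyadically in $\xi$, and let $B_\lambda$ be the operator given by the piece with $|\xi|\sim\lambda$. For all $\sigma,\sigma'$ its norm from $H^\sigma$ to $H^{\sigma'}$ is trivially $O(\lambda^{\nu+\sigma'-\sigma})$. Interpolating with the pair $(M\sigma,M\sigma')$ for large $M$, and summing over $\lambda$, we see that it suffices to prove
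$$\|B_\lambda\|_{L^2\to L^2}\le C\lambda^{\nu-\delta}\qquad(\delta<\delta_0).\tag{4.3}$$

Write the dyadic piece as $\lambda^\nu\operatorname{Op}_\lambda(q)$. The new symbol $q$ is bounded in $C_b^\infty$ and supported in $\Sigma=K'\times\{1/2\le|\xi|\le2\}$.

Along the flows of $\pm h$, the quantity $|\xi|$ changes by at most a fixed factor. Multiply $h$ by a cut-off equal to $1$ on a much larger annulus. By Lemma 3.1(b), the new propagators keep the ranges of $\operatorname{Op}_\lambda(q)$ and of its adjoint inside that annulus, up to $O(\lambda^{-\infty})$ in every Sobolev norm. Duhamel's formula shows that $B_\lambda$ changes by $O(\lambda^{-\infty})$. We are therefore in the setting of Section 3.

For an interval $I$ and a reference time $t_0$, define operators on $L^2(\mathbb R^{2N})$ by
$$\mathcal K_\pm(t)G=G\circ\Phi_\pm^{t,t_0},\qquad\mathcal B_I=\int_I\mathcal K_+(t)\,F(t,\cdot)\,\mathcal K_-(t)^{-1}dt.$$
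The $\mathcal K_\pm$ are unitary, and $\|\mathcal B_I\|$ does not depend on $t_0$.

**Lemma 4.2.** $\|B_\lambda\|\le C\lambda^\nu\big(\|\mathcal B_{[0,T]}\|+\ell\big)$.

*Proof.* Take $t_0=0$. Fix $\psi\in L^2$ and $p\in\mathbb R^{2N}$, and put
$$\rho(t)=\Phi_+^{t,0}p,\qquad y(t)=\langle U_-(t)\psi,U_+(t)\varphi_p\rangle,\qquad M(t)=\lambda^{-N/2}\psi^*\big(\Phi_-^{0,t}\rho(t)\big).$$
By Lemma 3.1, we have $|y|\le CM$ and
$$\lambda^{-\nu}\langle B_\lambda\psi,\varphi_p\rangle=\int_0^T\big(q(t,\rho(t))\,y(t)+O(\ell M(t))\big)dt,\qquad y'=2i\lambda h_t(\rho(t))\,y+O(\lambda\ell M).$$

Fix $t\in J$. For $s\in J$ we have $\rho(s)=\rho(t)+O(\ell)$ and $M(s)\le CM(t)$. So $v(s)=e^{-i\Theta(s,\rho(t))}y(s)$ satisfies $|v|+\ell|v'|\le CM(t)$. By (3.1), the contribution of $J$ is at most $C\ell\,(F(t,\rho(t))+\ell)M(t)$. Averaging over $t\in J$ and summing over $J$ gives
$$\lambda^{-\nu}|\mathcal TB_\lambda\psi(p)|\le C\int_0^T\big(F(t,\rho(t))+\ell\big)\,\psi^*\big(\Phi_-^{0,t}\rho(t)\big)\,dt.$$
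It remains to take $L^2$ norms in $p$. ∎

### 4.3. Broken rays

Let $I=[t_0,t_0+\tau]$ and $t_1,\dots,t_n\in I$; these times are not ordered. The *broken ray* issued from $p$ is
$$\rho_1=\Phi_+^{t_1,t_0}p,\qquad\rho_2=\Phi_-^{t_2,t_1}\rho_1,\qquad\rho_3=\Phi_+^{t_3,t_2}\rho_2,\ \dots$$
It stays within $O(\tau)$ of $p$. Since $F$ vanishes outside $\Sigma$, only points $p$ within $O(\tau)$ of $\Sigma$ matter. For small $\tau$ our hypotheses hold near these points. We denote by $\mathbb E$ and $\mathbb P$ averages and proportions with respect to the times $t_i\in I$.

**Lemma 4.3.** *Let $n\ge2$, $\mu\ge1$, $0<\vartheta\le1$ and $\alpha\ge1-1/\mu$. Assume that for all small $\tau$, and all $I$ and $p$ as above,*
$$\mathbb E_{t_n}\sup_\omega\ \mathbb P_{t_1,\dots,t_{n-1}}\big(|h_{t_n}(\rho_n)-\omega|\le\tau^\mu\big)\le C\tau^\vartheta.\tag{4.4}$$
*Then $\|\mathcal B_{[0,T]}\|\le C\lambda^{-\vartheta/(4n\mu)}$.*

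*Proof.* Divide $[0,T]$ into equal intervals $I$ of length $\tau\in[\ell^{1/\mu},2\ell^{1/\mu}]$. The alternating product $\mathcal B_I\mathcal B_I^*\mathcal B_I\cdots$ of $n$ factors has norm $\|\mathcal B_I\|^n$. It sends $G$ to
$$p\mapsto\tau^n\,\mathbb E\big[F(t_1,\rho_1)\cdots F(t_n,\rho_n)\,G(\Psi p)\big],$$
where $\Psi$ depends on the times and preserves Lebesgue measure. Bound the first $n-1$ factors by a constant. The Cauchy–Schwarz inequality gives
$$\big(\tau^{-1}\|\mathcal B_I\|\big)^{2n}\le C\sup_p\mathbb E\,F(t_n,\rho_n)^2.$$

For fixed $t=t_n$, apply Lemma 3.2 to the distribution of $\rho_n$. Condition (3.2) holds with $\theta=1$ and $\beta(s)=h_s(p)-h_t(p)$, because the error is $O(\ell^\alpha\tau)=O(\ell)$. So (4.4) yields $\|\mathcal B_I\|\le C\tau^{1+\vartheta/(2n)}$. Now sum over $I$. ∎

### 4.4. Operators of finite type

Under the hypotheses of Theorem 2.3(i), we prove (4.4) with $n=2m-1$, $\mu=m$ and $\vartheta=1/(4m)$. This gives (4.3), since $\vartheta/(4n\mu)>1/(32m^3)$.

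Let $\mathfrak g$ be the free Lie algebra on generators $\mathsf x_j$, $j\ge0$, of weight $j+1$, modulo the terms of weight greater than $m$. Let $\mathfrak g'=[\mathfrak g,\mathfrak g]$, and fix a norm on its dual.

Put $X_j=\partial_t^jk|_{t_0}/j!$. Define a linear form $\Lambda$ on $\mathfrak g'$ as follows. A bracket of $l$ generators, of weight $w\le m$, is sent to $\kappa(t_0)^{l-1}\tau^{w-1}$ times the value at $p$ of the same Poisson bracket of the $X_j$. The hypothesis and compactness give $|\Lambda|\ge c\tau^{m-1}$.

Let $\mathsf x(s)=\sum s^j\mathsf x_j$, and define automorphisms of $\mathfrak g$ by $\mathsf E_\pm'=\pm\mathsf E_\pm\operatorname{ad}\mathsf x(s)$, $\mathsf E_\pm(0)=\mathrm{Id}$. Set $\mathsf W=\mathsf E_+\mathsf E_-^{-1}$ and $\mathsf y(s)=\mathsf E_+(s)\mathsf x(s)$. Then $\mathsf W'\mathsf W^{-1}=2\operatorname{ad}\mathsf y$. The function
$$Z(s_1,\dots,s_n)=\mathsf W(s_1)\mathsf W(s_2)^{-1}\cdots\mathsf W(s_{n-2})\mathsf W(s_{n-1})^{-1}\,\mathsf y(s_n)-\mathsf x(s_n)$$
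is a $\mathfrak g'$-valued polynomial of degree less than $m$. We claim that, for $t_i=t_0+\tau s_i$,
$$k_{t_n}(\rho_n)=k_{t_n}(p)+\Lambda\big(Z(s_1,\dots,s_n)\big)+O(\tau^\alpha|\Lambda|).\tag{4.5}$$

Indeed, the left side is the value at $p$ of
$$\mathcal K_+(t_1)\mathcal K_-(t_1)^{-1}\,\mathcal K_-(t_2)\mathcal K_+(t_2)^{-1}\cdots\mathcal K_+(t_n)\,k_{t_n},$$
and $\mathcal K_\pm'=\pm\kappa(t)\mathcal K_\pm H_{k_t}$. Iterate the integral form of these equations, and expand $k_t$ by Taylor's formula. The terms of weight greater than $m$ and the remainders are $O(\tau^m)=O(\tau|\Lambda|)$. Apart from $k_{t_n}(p)$, every other term is a bracket at $p$ multiplied by an iterated integral containing factors $\kappa$. Replacing these factors by $\kappa(t_0)$ costs $O(\tau^\alpha|\Lambda|)$ and produces $\Lambda(Z)$. This proves (4.5).

Next, the linear map $\Lambda\mapsto\nabla_{s_1,\dots,s_{n-1}}\Lambda(Z)$ is injective. Suppose this gradient vanishes identically. For $2\le l\le m$, differentiate in $s_1,s_3,\dots,s_{2l-3}$, and then set $s_{2i-1}=s_{2i}$ for all $i<m$. We find
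$$\Lambda\big([\mathsf y(s_2),[\dots,[\mathsf y(s_{2l-2}),\mathsf y(s_n)]\dots]]\big)=0.$$
Since $\mathsf y(s)\equiv\mathsf x(s)$ modulo $\mathfrak g'$, the elements $\mathsf y(s)$ generate the nilpotent algebra $\mathfrak g$. So these brackets span $\mathfrak g'$, and $\Lambda=0$.

Therefore $Q=\Lambda(Z)/|\Lambda|$ satisfies the hypothesis of Lemma 3.3(b), with a uniform constant. Use that lemma with $\varepsilon=C\tau^{1/2}$. Together with (4.5) and $h_{t_n}=\kappa(t_n)k_{t_n}$, it gives (4.4).

### 4.5. General Hölder coefficients

Assume (2.2). We prove (4.4) with $n=m+1$, $\mu=m+3$ and $\vartheta=2^{-m-2}$, so that $\vartheta/(4n\mu)=\delta_m$.

Write $H_t=H_{h_t}$. Since $H_{g_t}^j=(2h_t)^jH_t^j$ and $h_{t'}=\sqrt{g_{t'}}$, the chain rule shows that (2.2) also holds with $h$ in place of $g$.

For a smooth function $G$, moving a break time gives
$$\partial_{t_i}\big[G(\rho_{i+1})\big]=\pm2\,H_{t_i}\big(G\circ\Phi_\mp^{t_{i+1},t_i}\big)(\rho_i),\tag{4.6}$$
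where $\pm$ is the sign of the leg ending at $\rho_i$. The function evaluated at $\rho_i$ does not depend on $t_1,\dots,t_{i-1}$, so (4.6) can be iterated.

For $s,t\in I$ we have $H_sh_t=H_s(h_t-h_s)=O(\tau^\alpha)$ in $C_b^\infty$. Hence $h_{t_n}\circ\Phi_\mp^{t_n,t_{n-1}}=h_{t_n}+O(\tau^{1+\alpha})$. The first application of (4.6) to $\phi=h_{t_n}(\rho_n)$ thus produces the function $H_{t_{n-1}}h_{t_n}+O(\tau^{1+\alpha})$, which has size $O(\tau^\alpha)$.

In the later applications, omitting a flow costs $O(\tau^{1+\alpha})$, and replacing $H_{t_i}$ by $H_{t_{n-1}}$ costs $O(\tau^{2\alpha})$. So, for $1\le j\le m$,
$$\partial_{t_{n-j}}\cdots\partial_{t_{n-1}}\phi=\pm2^j\big(H_{t_{n-1}}^jh_{t_n}\big)(p)+O(\tau^{2\alpha}).\tag{4.7}$$

Fix $t_n$ and divide the range of $t_{n-1}$ into intervals $I'$ of length comparable to $\tau^2$. Those within $\tau^{5/4}$ of $t_n$ have total proportion $O(\tau^{1/4})$. On any other $I'$, the main term of (4.7) varies by $O(\tau^{2\alpha})$, and $2\alpha\ge3/2$. By (2.2), there is then a $j$ for which (4.7) has modulus at least $c\tau^{5/4}$ on the whole box $I^{j-1}\times I'$.

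This box has volume comparable to $\tau^{j+1}$. By Lemma 3.3(a), the set $\{|\phi-\omega|\le\tau^{m+3}\}$ fills a proportion at most $C(\tau^{3/4})^{2^{-m-1}}\le C\tau^\vartheta$ of it. This proves (4.4).

### 4.6. The exponents $3/4$ and $7/8$

It suffices to bound $\|\mathcal B_{I_0}\|$ when $I_0$ has a small fixed length $\tau_0$. For adjacent intervals $I,I'\subset I_0$ set
$$M(I,I')=\sup_{p,\pm}\int_{I'}\int_IF\big(t',\Phi_\mp^{t',t}\Phi_\pm^{t,t_0}p\big)^2\,dt\,dt'.$$
The pairings $\langle\mathcal B_I^*G,\mathcal B_{I'}^*G'\rangle$ and $\langle\mathcal B_IG,\mathcal B_{I'}G'\rangle$ each contain two factors $F$. Apply the Cauchy–Schwarz inequality, grouping $G$ with the factor at time $t'$ and $G'$ with the factor at time $t$. As the flows preserve measure,
$$\|\mathcal B_I\mathcal B_{I'}^*\|,\ \|\mathcal B_I^*\mathcal B_{I'}\|\le\big(M(I,I')M(I',I)\big)^{1/2}.\tag{4.8}$$

Fix $p$ and $t'\in I'$, and let $d=\operatorname{dist}(t',I)>0$. Put $\rho(t)=\Phi_\pm^{t,t_0}p$ and $\phi(t)=k_{t'}(\Phi_\mp^{t',t}\rho(t))$. Condition (3.2) holds at time $t'$ on any bounded set, with $\theta(s)=\kappa(s)/\kappa(t')$ and $\beta=0$. By Lemma 3.2, the inner integral in $M(I,I')$ is at most
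$$C\sup_\omega\big|\{t\in I:|\phi(t)-\omega|\le\ell\}\big|.\tag{4.9}$$

We have $k_{t'}\circ\Phi_\mp^{t',t}=k_t+\int_t^{t'}\dot k_s\circ\Phi_\mp^{s,t}\,ds$. So (4.6) gives $\phi'(t)=\pm2\kappa(t)(t'-t)\overline\Gamma(t)$, where
$$\overline\Gamma(t)=\int_0^1\Gamma\big(t+y(t'-t),t\big)\,dy,\qquad\Gamma(s,t)=H_{k_t}\big(\dot k_s\circ\Phi_\mp^{s,t}\big)(\rho(t)).$$
The function $\Gamma$ is $C^1$. Up to errors $O(\tau_0^\alpha)$, and with the right sides evaluated at $(t_0,p)$,
$$\Gamma=H\dot k,\qquad\partial_s\Gamma=H\ddot k\mp\kappa H^2\dot k,\qquad\partial_t\Gamma=\pm2\kappa H^2\dot k .$$
With the same error, $\overline\Gamma'=\frac12(H\ddot k\pm3\kappa H^2\dot k)$.

Under hypothesis (i) of Theorem 2.4, we get $|\overline\Gamma|\ge c$. Then (4.9) is $O(\min(1,\ell/d))$, and $M(I,I')\le C\ell\log\lambda$.

Under hypothesis (iii), either $|\overline\Gamma|\ge c$ on $I$ or $|\overline\Gamma'|\ge c$ on $I$. In the second case, remove the interval where $|\overline\Gamma|\le(\ell/d)^{1/2}$. On the two remaining intervals $|\phi'|\ge c(\ell d)^{1/2}$. In both cases (4.9) is $O((\ell/d)^{1/2})$, so $M(I,I')\le C\ell^{1/2}$.

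Finally, any two bounded operators satisfy
$$\|B_1+B_2\|^2\le\max_i\|B_i\|^2+\|B_1B_2^*\|+2\|B_1^*B_2\|,$$
because $B_1^*B_1+B_2^*B_2$ has the same norm as the matrix $(B_iB_j^*)_{i,j}$. Bisect $I_0$ repeatedly and use (4.8). After $O(\log\lambda)$ steps the intervals have length at most $\ell$, and there $\|\mathcal B_I\|\le C\ell$. We obtain
$$\|\mathcal B_{I_0}\|\le C\lambda^{-1/4}\log\lambda\quad\text{under (i)},\qquad\|\mathcal B_{I_0}\|\le C\lambda^{-1/8}\log\lambda\quad\text{under (iii)}.$$
This completes the proof of Proposition 4.1. ∎

### 4.7. Final estimate

Let $u$ be supported in $[0,T]\times K$. In (4.1), multiply $q_\pm$ by a cut-off which is supported in $K'$ and equal to $1$ near $K$. The error is a smoothing operator applied to $(u,\partial_tu)$, and we include it in $f$. Then $\tilde z=(U_+^{-1}z_+,U_-^{-1}z_-)$ solves
$$\tilde z'=\mathcal Q(t)\tilde z+\tilde f,$$
where $\mathcal Q$ is off-diagonal and of order $1-\alpha$ on the Sobolev scale.

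Choose $\varepsilon>0$ with $1-\alpha+2\varepsilon<\delta_0$. By Proposition 4.1, $B[\gamma]=\int\gamma(t)\mathcal Q(t)\,dt$ has order $-2\varepsilon$, uniformly over measurable scalar functions $|\gamma|\le1$. We claim that
$$B_j(t,s)=\int_{s<t_1<\dots<t_j<t}\mathcal Q(t_j)\cdots\mathcal Q(t_1)\,dt_1\cdots dt_j$$
has order $-j\varepsilon$, uniformly in $s$ and $t$.

To see this, divide $[s,t]$ into $M\geq2$ equal intervals, and let $\iota(t_i)$ be the index of the one containing $t_i$. Replace each condition $t_{i+1}>t_i$ by $\iota(t_{i+1})>\iota(t_i)$. The domain changes by a set of measure $O(1/M)$, so the error is an operator of order $j(1-\alpha)$ with norm $O(1/M)$.

The indicator function of $\{1,\dots,M-1\}$ in $\mathbb Z/2M\mathbb Z$ has Fourier coefficients of total size $O(\log M)$. Expanding it separates the variables. The modified integral becomes a linear combination of products $B[\gamma_j]\cdots B[\gamma_1]$, with coefficients of total size $O(\log^jM)$.

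For $w$ with spectrum in $\{\langle\xi\rangle\sim\lambda\}$, $\lambda\geq2$, take $M\approx\lambda^{j(1-\alpha+2\varepsilon)}$. We get
$$\|B_jw\|_{H^{\sigma+j\varepsilon}}\le C\lambda^{-j\varepsilon}(\log\lambda)^j\|w\|_{H^\sigma}.$$
Summing over dyadic $\lambda$ proves the claim.

Choose $n$ with $n\varepsilon\ge1-\alpha$, and put $B_0=\mathrm{Id}$. Iterating Duhamel's formula gives
$$\tilde z(t)=\sum_{j=0}^n\Big(B_j(t,0)\tilde z(0)+\int_0^tB_j(t,s)\tilde f(s)\,ds\Big)+\int_0^tB_n(t,s)\mathcal Q(s)\tilde z(s)\,ds.$$
All the operators $B_j$, and also $B_n\mathcal Q$, are bounded on $H^{\sigma+1/2}$. Moreover, the equation itself gives
$$E_{\sigma-1}(t)\le E_{\sigma-1}(0)+C\int_0^t\big(E_\sigma+\|Lu\|_{H^\sigma}\big)\,ds.$$
Together with (4.2), this yields
$$E_\sigma(t)\le CE_\sigma(0)+C\int_0^t\big(E_\sigma(s)+\|Lu(s)\|_{H^\sigma}\big)\,ds.$$
Gronwall's lemma gives (1.2). ∎

### 4.8. Generic perturbations

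We now prove Theorem 2.6. Let $\mathcal J$ be the space of $m$-jets at $x=0$ of $\mathrm{Sym}$-valued functions. For $\mathsf a,\mathsf b\in\mathcal J$ and $|\xi|=1$ put
$$\mathsf G(\mathsf a,\mathsf b,\xi)=\Big(H^j_{\mathsf a\xi\cdot\xi}(\mathsf b\xi\cdot\xi)\big|_{x=0}\Big)_{1\le j\le m}\in\mathbb R^m.$$
This map is polynomial, and linear in $\mathsf b$. If $\mathsf a(0)>0$ it is onto in $\mathsf b$: the choices $\mathsf b=(x\cdot\xi)^jI$ give an invertible triangular system.

Let $\mathcal S$ be the set of pairs $(\mathsf a,\mathsf b)$ such that $\mathsf G(\mathsf a+R,\mathsf b+R',\xi)=0$ for some $R,R'\in\mathrm{Sym}$ and some $|\xi|=1$, with $\mathsf a(0)+R>0$. It is semi-algebraic, of codimension at least
$$m-N(N+1)-(N-1)=N+2.$$
Its closure has the same codimension, and $[0,T]\times\mathbb T^N$ has dimension $N+1$. By Thom's jet transversality theorem and compactness, for an open dense set of $A$ the spatial jets of $(A,\partial_tA)$ stay at a positive distance from $\mathcal S$.

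Fix such an $A$, and any admissible $R$. For $t\ne t'$ write $a(t')-a(t)=(t'-t)(\overline A+R')$, where $\overline A$ is the average of $\partial_tA$ between $t$ and $t'$, and $R'\in\mathrm{Sym}$. For small $|t-t'|$, the jets of $(A(t),\overline A)$ are at distance at least $c$ from $\mathcal S$.

The jets of $a(t)$ lie in a compact set on which $\mathsf G$ has a uniformly bounded right inverse in $\mathsf b$. Hence $|\mathsf G(a(t),\overline A+R',\xi)|\ge c'>0$, whatever the size of $R'$. Otherwise a change of size less than $c$ in the jet of $\overline A$ would reach $\mathcal S$. Since $H_{g_t}g_t=0$, this is (2.2), and Theorem 2.5 applies. ∎

## 5. Counterexamples

### 5.1. Pulses and their superposition

Let $\eta=\lambda^{-\varepsilon}$, with $\varepsilon>0$ small. Take a smooth function $f$ with $f(y+\pi)=-f(y)$, whose restriction to $[-\pi/2,\pi/2]$ is non-negative, supported in $[-\eta,\eta]$, bounded by $C/\eta$ and of integral $\pi$. Then $|f|$ has mean value $1$, and
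$$f(y)e^{\pm iy}=|f(y)|\,(1+O(\eta)).$$
Let $P$ solve $P''=2f$ with $P(y+\pi)=-P(y)$. The functions $P$ and $P'$ are bounded uniformly in $\eta$.

Suppose we are given an interval $[s_0,s_1]$, a number $1\le\gamma\le\lambda\eta$, and a smooth phase $\theta$ with $\theta(s_0)=0$, $\theta'\ge c$ and bounded derivatives. Let $\beta$ equal $1$ on $[s_0,s_1]$, vanish outside its $1/\lambda$-neighbourhood, and satisfy $\beta^{(j)}=O(\lambda^j)$. Define a new time $s$ and a factor $r_\lambda=\kappa^2$ by
$$t=t(s)=s+\gamma\lambda^{-2}\beta(s)P(\lambda\theta(s)),\qquad\kappa=ds/dt.$$
Then $\kappa-1=O(\gamma/\lambda)$ and $\partial_s\kappa=O(\gamma/\eta)$, so
$$\|r_\lambda-1\|_{C^\alpha}\le C\gamma\lambda^{\alpha-1}/\eta.\tag{5.1}$$
The variation of $r_\lambda$ before $s_0$ is $O(1)$. The equation $Lu=0$ becomes
$$\partial_s^2u-2q\,\partial_su-\operatorname{div}\big(A(t(s),x)\nabla u\big)=0,\qquad q=-\frac{\partial_s\kappa}{2\kappa}=\frac{t''(s)}{2t'(s)}.\tag{5.2}$$
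On $[s_0,s_1]$, with $\varpi=\gamma\theta'^2|f(\lambda\theta)|$, we have
$$q\,e^{\pm i\lambda\theta}=\varpi\,(1+O(\eta))+O(1),\qquad\int_{s_0}^s(\varpi-\gamma\theta'^2)=O(\gamma/\lambda).\tag{5.3}$$

Let $\alpha_*=1$ for Theorem 2.3(ii) and $\alpha_*=3/4$ for Theorem 2.4(ii). In the next two subsections we prove the following statement.

**(∗)** *For all $\alpha<\alpha_*$ and $\delta>0$, the parameters can be chosen, as $\lambda\to\infty$, so that $r_\lambda-1$ is supported in $]t_*-\delta,t_*[$ and tends to $0$ in $C^\alpha$. Moreover, (5.2) has a solution whose data at $s_0$ are supported in $|x-x_*|\le\delta$ and are polynomially bounded in $\lambda$ in every Sobolev norm, while at $s_1$ every Sobolev norm of $(u,\partial_su)$, of any real order, grows faster than any power of $\lambda$.*

This implies breakdown. Choose $\alpha_j\uparrow\alpha_*$, and place successive perturbations on disjoint intervals increasing to $t_*$, with $\|r_{\lambda_j}-1\|_{C^{\alpha_j}}\le2^{-j-1}$. Put $r=1+\sum_j(r_{\lambda_j}-1)$, which belongs to every $C^\alpha$ with $\alpha<\alpha_*$.

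Continue the $j$-th solution back to $t=0$. The constants in the classical energy estimates depend on the variation of $r$ up to $s_0$, which is bounded independently of $\lambda_j$. Taking $\lambda_j$ large and normalizing, we obtain data supported in $|x-x_*|\le Ct_*$, of norm at most $1$ in $H^j\times H^j$, whose solution has norm at least $j$ in $H^{-j}\times H^{-j}$ at some time before $t_*$.

Apply the Banach–Steinhaus theorem on the Fréchet space of smooth data supported in that ball. For a residual set of data, $(u,\partial_tu)$ is unbounded in every $H^{-j}\times H^{-j}$ as $t\uparrow t_*$. The supports stay in a fixed compact set, so it is unbounded in $\mathcal D'$.

### 5.2. Points of infinite type

Assume that $A$ is not of finite type at $(t_*,\rho_*)$, where $\rho_*=(x_*,\xi_*)$. Let $\mathcal L$ be the Poisson Lie algebra generated by the functions $\partial_t^jk|_{t_*}$. All of $[\mathcal L,\mathcal L]$ vanishes at $\rho_*$. We first build an approximate joint eigenfunction of $\mathcal L$.

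**Lemma 5.1.** *There is $\psi\in C_c^\infty(\{|x-x_*|\le\delta\})$, with $\|\psi\|_{L^2}=1$ and polynomially bounded Sobolev norms, which is a superposition of packets near $\rho_*$ and satisfies*
$$\lambda\,\big\|\big(\operatorname{Op}_\lambda(X)-X(\rho_*)\big)\psi\big\|_{L^2}\le C_X\,\eta^{-1/2}\qquad(X\in\mathcal L).$$
*Here each $X$ is cut off outside a neighbourhood of $\rho_*$.*

*Proof.* The space $E=\{H_X(\rho_*):X\in\mathcal L\}$ is isotropic. Choose $Z_1,\dots,Z_d\in\mathcal L$ giving a basis of $E$. For small $y\in\mathbb R^d$ put
$$Z=\sum y_iZ_i,\qquad e_y=\exp H_Z,\qquad\rho(y)=e_y\rho_* .$$
The Taylor series in $y$ of $X\circ e_y$ is $\sum H_Z^jX/j!$. Its terms lie in $\mathcal L$, and in $[\mathcal L,\mathcal L]$ for $j\geq1$. Thus, up to errors $O(|y|^\infty)$, we have $X(\rho(y))=X(\rho_*)$, and the vectors
$$H_X(\rho(y))=de_y\,H_{X\circ e_y}(\rho_*),\qquad\partial_i\rho(y)=de_y\int_0^1H_{Z_i\circ e_{sy}}(\rho_*)\,ds$$
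lie in the isotropic space $de_y(E)$. The $\partial_i\rho$ are linearly independent. Consequently there are smooth functions $b_i$ (depending on $X$) and $S$ such that, up to $O(|y|^\infty)$,
$$H_X(\rho(y))=\sum b_i(y)\,\partial_i\rho(y),\qquad\xi(y)\cdot dx(y)=dS(y).$$

Put $\phi_y=e^{i\lambda S(y)}\varphi_{\rho(y)}$ and $\psi_0=\int\chi(\eta^{-1/2}y)\,\phi_y\,dy$, where $\chi\ge0$ is a bump function. On the support of the integrand, flat errors are $O(\lambda^{-\infty})$. Differentiating the Gaussian, and expanding $X$ to second order at $\rho(y)$, we find
$$\lambda\big(\operatorname{Op}_\lambda(X)-X(\rho_*)\big)\phi_y=i\sum b_i(y)\,\partial_{y_i}\phi_y+\big(\text{a packet at }\rho(y)\big).$$
After an integration by parts, $\lambda(\operatorname{Op}_\lambda(X)-X(\rho_*))\psi_0$ is $\eta^{-1/2}$ times an integral of packets at $\rho(y)$ over $|y|\le C\eta^{1/2}$. By almost orthogonality, such an integral has squared norm $O((\eta^{1/2}\ell)^d)$.

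On the other hand,
$$\langle\phi_y,\phi_{y'}\rangle=\exp\Big(-\tfrac\lambda4|\rho(y)-\rho(y')|^2+iO(\lambda|y-y'|^3)+iO(\lambda^{-\infty})\Big),$$
so $\|\psi_0\|^2\ge c(\eta^{1/2}\ell)^d$. Cut off the exponentially small tails of $\psi_0$, and normalize. ∎

Take
$$s_0=t_*-2\eta,\qquad s_1=t_*-\eta,\qquad\theta'(s)=2k_s(\rho_*),\qquad\gamma=\eta^{-1}\log^2\lambda.$$
By (5.1), $r_\lambda\to1$ in $C^\alpha$ if $2\varepsilon<1-\alpha$. By (5.3), $\int_{s_0}^{s_1}\varpi$ is comparable to $\log^2\lambda$.

Let $D(s)$ be $\operatorname{Op}(k_{t(s)})$, cut off near $\xi=0$, plus a constant making it positive. By (5.2), the functions $z_\pm=\kappa^{1/2}(\partial_su\mp iDu)$ satisfy
$$\partial_sz_\pm=\mp iDz_\pm+qz_\mp+(\text{operators bounded on }L^2)\,z.$$
By (5.3), the propagator of this system from $s'$ to $s\geq s'$ has norm at most $C\exp\int_{s'}^s\varpi$.

Expand $k_s$ at $t_*$ to an order $M$ with $\lambda\eta^M\le1$, and use $t(s)-s=O(\gamma\lambda^{-2})$. Lemma 5.1 gives $\|(D(s)-\lambda\theta'(s)/2)\psi\|\le C\eta^{-1/2}$. Hence
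$$z^0_\pm=\exp\Big(\mp\tfrac i2\lambda\theta(s)+\int_{s_0}^s\varpi\Big)\psi$$
solves the system with an error of norm at most $C(\eta^{-1/2}+\eta\varpi)\exp\int_{s_0}^s\varpi$.

Take the exact solution with $u(s_0)=0$ and $\partial_su(s_0)=\kappa^{-1/2}\psi$. At $s_1$ it differs from $z^0$ by a relative error $O(\eta^{1/2}+\eta\log^2\lambda)$. Thus $|\langle z_+(s_1),\psi\rangle|\ge e^{c\log^2\lambda}$ for large $\lambda$. Since $\psi$ has polynomially bounded Sobolev norms, this proves (∗) and Theorem 2.3(ii). ∎

### 5.3. Optimality of the exponent $3/4$

Let $N=1$ and $c=\sqrt A$. We keep the resonance alive in a thin strip around a single ray. Take
$$s_0=t_*-\delta/2,\qquad s_1=s_0+\eta,\qquad n=\lceil\log^2\lambda\rceil,\qquad\gamma=n\lambda^{1/4}/\eta,$$
with $\delta<t_*$ and $\varepsilon<1/8$. By (5.1), $r_\lambda\to1$ in $C^\alpha$ if $2\varepsilon<3/4-\alpha$.

**The phases.** Let $\Gamma$ be the integral curve of $\partial_s+c(s,x)\partial_x$ through $(s_0,x_*)$, and put $c_*=c(s_0,x_*)$. Solve
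$$(\partial_s+c\,\partial_x)\phi_+=0,\qquad\phi_+(s_0,x)=(x_*-x)/(2c_*).$$
Define $\theta$ by $\theta'=-2c\,\partial_x\phi_+|_\Gamma$ and $\theta(s_0)=0$, so that $\theta'=1+O(\eta)$ on $[s_0,s_1]$. Then solve $(\partial_s-c\,\partial_x)\phi_-=0$ with $\phi_-=-\theta$ on $\Gamma$. On $\Gamma$ we have $\partial_x\phi_-=\partial_x\phi_+$. Therefore
$$\phi_+-\phi_--\theta=O\big(\operatorname{dist}(\cdot,\Gamma)^2\big).\tag{5.4}$$

Let $Y_\pm=\partial_s\pm c(t(s),x)\partial_x$. By (5.2), the functions $v_\pm=\kappa^{1/2}(\partial_su\mp c(t(s),x)\partial_xu)$ satisfy the linear system $Y_\pm v_\pm=qv_\mp+O(|v|)$. Note also that $\lambda Y_\pm\phi_\pm=O(\gamma/\lambda)$.

**Rescaling.** Let $Y_+\zeta=0$ with $\zeta(s_0,x)=x_*-x$, and set
$$y_1=\frac{s-s_0}{\eta},\qquad y_2=\frac{\zeta}{2c_*\eta\ell},\qquad W_+=e^{-i\lambda\phi_+}v_+,\qquad W_-=\lambda^{1/4}e^{-i\lambda\phi_-}v_- .$$
We work in the square $0\le y_1,y_2\le1$. It lies within $O(\eta\ell)$ of $\Gamma$, so $\lambda$ times (5.4) is $O(\eta^2)$ there.

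Along $Y_+$ the variable $y_2$ is constant. Along $Y_-$ we have $dy_2=(1+O(\eta))\,ds/(\eta\ell)$ and $dy_1=O(\ell)\,dy_2$. By (5.3),
$$\begin{aligned}dW_+&=\lambda^{-1/4}\varpi\,(1+O(\eta))\,W_-\,ds+O(\eta|W|)\,dy_1&&\text{along }Y_+,\\ dW_-&=\lambda^{1/4}\varpi\,(1+O(\eta))\,W_+\,ds+O(\eta|W|)\,dy_2&&\text{along }Y_-.\end{aligned}\tag{5.5}$$
Again by (5.3), on any segment of these characteristics the positive measures $\lambda^{-1/4}\varpi\,ds$ and $\lambda^{1/4}\varpi\,ds$ have the same mass as $n\,dy_1$ and $n\,dy_2$, respectively, up to $O(\eta n)$. So, in the integral of a function $G$, replacing the former measures by the latter costs
$$O(\eta n)\,\big(\sup|G|+\operatorname{Var}G\big).\tag{5.6}$$

**The model solution.** The system $\partial_{y_1}W_+=nW_-$, $\partial_{y_2}W_-=nW_+$ has the non-negative solution
$$W_+^0=\sum_{j\ge0}\frac{(n^2y_1y_2)^j}{j!^2},\qquad W_-^0=ny_2\sum_{j\ge0}\frac{(n^2y_1y_2)^j}{j!\,(j+1)!}.$$
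With $\mathcal E=e^{(n+1)(y_1+y_2)}$ we have $W^0_\pm\le\mathcal E$, $|\nabla W^0_\pm|\le n\mathcal E$ and $W^0_-\le ny_2\mathcal E$. Put $W^1=\chi(y_2/\eta)W^0$, where $\chi$ is smooth, non-decreasing, zero on $]-\infty,0]$ and equal to $1$ on $[1,\infty[$.

Choose Cauchy data for $u$ at $s_0$ which vanish for $y_2\le0$ and give $W=W^1$ for $0\le y_2\le1$. This prescribes $\partial_su$ and $\partial_xu$. Integrate the latter from the side $y_2\le0$, and cut off in $1\le y_2\le2$. The data have small support and polynomially bounded Sobolev norms. By finite propagation speed, $W=0$ on $y_2=0$.

**Comparison.** Integrating (5.5) along characteristics gives $W=W^{\rm in}+\mathcal VW$ in the square. Here $\mathcal V$ is a linear integral operator and $W^{\rm in}$ contains the incoming values. We use the norm $\max_\pm\sup|W_\pm|/\mathcal E$.

The weight $\mathcal E$ increases along both families of characteristics. By (5.6), for large $\lambda$,
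$$\|\mathcal V\|\le\frac n{n+1}+O(\eta n)\le1-\frac1{2n+2}.$$

The function $W^1$ has the same incoming values as $W$, and its variation along a characteristic is $O(n\mathcal E)$. The cut-off $\chi$ contributes an error $O(n\eta\mathcal E)$, since $W_-^0\le n\eta\mathcal E$ where $\chi'\neq0$. Thus (5.6) gives $\|W^1-W^{\rm in}-\mathcal VW^1\|=O(\eta n^2)$, and consequently
$$\|W-W^1\|=O(\eta n^3).$$

For $y_1=1$ and $1-1/n\le y_2\le1$, the term $j=n$ of the series and Stirling's formula give $W_+^0\ge c\,e^{2n}/n$. Since $\eta n^4\to0$, the same lower bound holds for $\operatorname{Re}W_+$, with a smaller $c$. Pair $v_+(s_1)$ with $e^{i\lambda\phi_+}$ times a non-negative bump function on this interval. We obtain
$$\|v_+(s_1)\|_{H^{-\sigma}}\ge e^{2n}\lambda^{-C_\sigma}\qquad\text{for every }\sigma\geq0.$$
As $n\ge\log^2\lambda$, this proves (∗) and Theorem 2.4(ii). ∎
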